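\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\grm{{\mathfrak m}}\def\grM{{\mathfrak M}}\def\grN{{\mathfrak N}}
\def\Z{{\mathbb Z}}\def\cG{{\mathcal G}}\def\cQ{{\mathcal Q}}\def\cR{{\mathcal R}}

\begin{document}
\title[Sums of powers of primes]{On the Waring--Goldbach problem for large exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every large integer satisfying the usual congruence condition is a sum of $(11/3+o(1))k\log k$ $k$-th powers of primes.
\end{abstract}
\maketitle

\section{Introduction}
The most efficient treatments of Waring's problem depend on the variables having many factors, and they are lost once the variables are required to be prime. For a prime $p$ with $p^{\theta}\|k$, put $\gamma=\theta+2$ if $p=2$ and $\theta>0$, and $\gamma=\theta+1$ otherwise. Let $K(k)=\prod_{(p-1)\mid k}p^{\gamma}$. The Waring--Goldbach problem asks for the least number $s=H(k)$ such that the equation
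\begin{equation}\label{WG}n=p_{1}^{k}+\dots+p_{s}^{k}\end{equation}
is soluble in primes for every large $n\equiv s\pmod{K(k)}$.

Much more is known about the corresponding number $G(k)$ for unrestricted variables. Br\"udern and Wooley \cite{BW} proved that $G(k)\leq\lceil k(\log k+4.20032)\rceil$, and Chow and Dietmann \cite{CD} have recently shown that $G(k)\ll k$. Both arguments extract factors from smooth numbers. For primes, Hua \cite{Hua} obtained $H(k)\leq k(4\log k+2\log\log k+O(1))$. Using the main conjecture in Vinogradov's mean value theorem \cite{BDG}, Kumchev and Wooley \cite{KW} refined this for large $k$ to
$$H(k)\leq(4k-2)\log k-(2\log 2-1)k-3.$$
The leading constant in the published bounds has thus remained equal to $4$ since Hua's work. Our purpose is to lower it.

\begin{thm}\label{main}
Let $\varepsilon>0$, let $k$ be large in terms of $\varepsilon$, and let $s\geq(11/3+\varepsilon)k\log k$. Then \eqref{WG} is soluble in primes for every sufficiently large $n\equiv s\pmod{K(k)}$. In particular,
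$$H(k)\leq\Big(\frac{11}{3}+o(1)\Big)k\log k.$$
\end{thm}

The constant $4$ arises as follows. Diminishing ranges need $2k\log k$ variables to cover the scales between $n$ and $n^{1/k^{2}}$, after which Weyl's inequality takes over, and Parseval's identity requires every scale to be covered twice. We keep this arrangement below $n^{1/k}$. Between $n$ and $n^{1/k}$ we cover the scales only $5/3+o(1)$ times.

To do so, we first subtract $k+1$ freely chosen prime powers from $n$. The remainder then has a small Fourier transform on the minor arcs. We reduce it greedily, choosing each prime of size $P$ from an interval of length slightly larger than $P^{2/5}$. The main point, Proposition \ref{transfer}, is that a greedy step preserves the bound for the Fourier transform. It holds for arbitrary bounded weights, and the exponent in its error term does not depend on $k$.

Two counting results are needed, and both apply once the length of the intervals exceeds $P^{2/5}$. The first is a maximal inequality for averages over arithmetic progressions. Its relation to Dirichlet polynomials goes back to Bourgain \cite{Bou}, and its proof combines C\'ordoba's $L^{2}$ method \cite{Cor} with a squaring argument in the spirit of Heath-Brown \cite{HB}. The second is an average bound for integer points close to short arcs, which we obtain by examining consecutive triples as in Swinnerton-Dyer \cite{SD}. Large Fourier coefficients are handled by the Hal\'asz--Montgomery method \cite{Mon}, which is also central to \cite{CD}.

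One expects $H(k)$ to be of order $k$, and we do not approach this. Even if the intervals could be made as short as $P^{\varepsilon}$, the present argument would only give the constant $3$, because the scales below $n^{1/k}$ are still covered twice.

\section{Notation and preliminary definitions}
Fix $0<\tau\leq1/100$, and put $\beta=3/5-\tau$ and $J=\lceil1/\tau\rceil$. We take $k$ large in terms of $\tau$, and $n$ large in terms of $k$ and $s$. Let $M_{0}=n/2$ and
$$P_{j}=M_{j}^{1/k},\quad L_{j}=P_{j}^{\beta},\quad H_{j}=P_{j}/L_{j},\quad V_{j}=P_{j}^{\tau/15},\quad M_{j+1}=M_{j}/L_{j}.$$
Let $T$ be the least multiple of $J$ with $(1-\beta/k)^{T}\leq1/k$, and write $X=P_{T}$. Then
\begin{equation}\label{TX}T\leq\beta^{-1}k\log k+J\qquad\text{and}\qquad X\leq P_{0}^{1/k}.\end{equation}
When the level $j\leq T$ is understood we omit it, and write $M'=M_{j+1}$, $M''=M_{j+2}$ and $L'=L_{j+1}$. Thus
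$$H=P^{2/5+\tau},\qquad M'=HP^{k-1},\qquad L^{2}\leq H^{3},\qquad L'=L^{1-\beta/k}\geq LP^{-1/k}.$$
A \emph{cell} is an interval $[iM',(i+1)M')$ with $i\in\Z$.

Implied constants may depend on $\tau$, $k$ and $s$. We write $A\lesssim B$ if $A\ll_{\varepsilon}n^{\varepsilon}B$ for every $\varepsilon>0$, and call a quantity negligible if it is $O(n^{-A})$ for every $A$. The exponents $c$, $c_{0}$ and $c_{1}$ below are positive and \emph{independent of $k$}. As usual, $e(y)=e^{2\pi iy}$.

A measure is a finitely supported function $\sigma:\Z\to\mathbb{C}$, and $\sigma(I)$ denotes its sum over a set $I$. Put
$$\widehat{\sigma}(\alpha)=\sum_{R}\sigma(R)e(\alpha R),\qquad\|\sigma\|_{j,\alpha}^{2}=M\int_{|\xi-\alpha|\leq1/M'}|\widehat{\sigma}(\xi)|^{2}d\xi.$$
The Fourier transform of $\Lambda(y)=\max(0,1-2|y|)$ is non-negative, and is $\gg1$ on $[-1,1]$. Hence
\begin{equation}\label{fejer}\|\sigma\|_{j,\alpha}^{2}\ll L\sum_{R,R'}\sigma(R)\overline{\sigma(R')}\Lambda\Big(\frac{R-R'}{M'}\Big)e\big(\alpha(R-R')\big).\end{equation}
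We say that a non-negative measure $\rho$ is \emph{spread at level $j$} if it is supported on $[M/2,2M]$, has $\rho(\Z)\ll1$, and satisfies
\begin{equation}\label{spread}\rho(I)\lesssim L^{-1}\quad\text{if }|I|=M',\qquad\quad\rho(I)\lesssim P^{-4/5+2\tau}\quad\text{if }|I|=M/L^{2},\end{equation}
for all intervals $I$. By \eqref{fejer}, such a measure has $\|\rho\|_{j,\alpha}\lesssim1$ for every $\alpha$.

Fix a smooth function $\omega\geq0$ supported on $[1,2]$ and equal to $1$ on $[4/3,5/3]$. Fix also a smooth function $\omega_{1}$ supported in $(0,4)$ and equal to $1$ on $[1,2]$. The greedy step at level $j$ with weight $f$ is the operator
$$\cG_{f}\sigma(t)=H^{-1}\omega(t/M')\sum_{P/2\leq x\leq2P}f(x)\sigma(t+x^{k}).$$
When $\sigma$ is supported on $[M/2,2M]$ the restriction on $x\in\mathbb{N}$ is redundant. By a \emph{window at $R$} we mean a smooth function $W$ supported on $x=R^{1/k}+O(H)$, with $W^{(i)}\ll H^{-i}$ for $0\leq i\leq2$. Examples are $\omega((R-x^{k})/M')$ and its product with $\omega((R'-x^{k})/M')$.

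Finally, let $\grM$ be the set of $\alpha\in\mathbb{R}/\Z$ for which $|q\alpha-a|\leq X^{4/5-k}$ for some coprime $a$ and $q$ with $1\leq q\leq X^{4/5}$, and let $\grm$ be its complement.

Sections \ref{sec3} and \ref{sec4} contain the two counting results. In Section \ref{sec5} we analyse one greedy step, and in Section \ref{sec6} we iterate it. The circle method is applied to the final remainder in Section \ref{sec7}.

\section{A maximal inequality for short sums}\label{sec3}
We use without comment the fact that, in a finite list of real numbers, the number of ordered pairs at distance $O(\Delta)$ is at most a constant times the number at distance at most $\Delta$. This follows by dividing the line into intervals of length $\Delta$ and applying Cauchy's inequality.

\begin{lem}\label{energy}
Let $1\leq D\leq n$ and $0<\Delta\ll D^{-3}$, and let $\mathcal{U}$ be a $\Delta$-separated set of $N$ positive numbers $u\asymp1$. Let $\cQ(D)$ count the solutions of
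$$|\log(lu)-\log(l'u')|\leq\Delta$$
with $u,u'\in\mathcal{U}$ and integers $1\leq l,l'\leq D$. Then $\cQ(D)\lesssim ND+N^{3/2}D^{1/2}$.
\end{lem}
\begin{proof}
By Cauchy's inequality, $\cQ(D)^{2}/N$ is at most the number of pairs of solutions with the same $u'$. Such a pair satisfies
$$|\log(l_{1}l_{2}'u_{1})-\log(l_{2}l_{1}'u_{2})|\leq2\Delta,$$
and $u_{1},l_{1},l_{1}'$ leave $O(1)$ choices for $u'$. The divisor bound therefore gives $\cQ(D)^{2}\lesssim N\cQ(D^{2})$.

In a solution counted by $\cQ(D^{2})$, write $l/l'=a/b$ in lowest terms and put $B=\max(a,b)$. Each fraction arises from $\lfloor D^{2}/B\rfloor$ pairs $(l,l')$. If $B\leq D$ this is at most $2D\lfloor D/B\rfloor$, so these solutions number at most $2D\cQ(D)$. For fixed $u$ and $u'$ we have $a/b=u'/u+O(\Delta)$ and $a\asymp b$, so a dyadic range of $B$ contains $O(1+B^{2}\Delta)$ possible fractions. When $D<B\leq D^{2}$, such a range contributes $O(D+D^{4}\Delta)=O(D)$. Hence
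$$\cQ(D)^{2}\lesssim ND\,\cQ(D)+N^{3}D,$$
and the lemma follows.
\end{proof}

For $R\asymp M$ put $\vartheta=\vartheta(R)=kR^{1-1/k}/(4M')$, so that $\vartheta\asymp1/H$. Let $W$ be a window at $R$ and let $|m|\leq2L$. On the support of $W$, the first two derivatives of $mx^{k}/(4M')-m\vartheta x$ are $O(H^{-1})$ and $O(H^{-2})$. Summing by parts twice, we obtain
\begin{equation}\label{window}H^{-1}\sum_{x}W(x)e\Big(\frac{mx^{k}}{4M'}\Big)\ll(1+H\|m\vartheta\|)^{-2},\end{equation}
where $\|y\|$ is the distance from $y$ to the nearest integer.

\begin{lem}\label{maximal}
Let $F(t)=\sum_{|m|\leq2L}a_{m}e(mt/(4M'))$ with $\sum|a_{m}|^{2}\ll1$, and let $0<\lambda\leq1$. There is a collection of $\lesssim\lambda^{-4}L/H$ cells with the following property. If $R\in[M/2,2M]$ lies in none of them and $W$ is any window at $R$, then
$$H^{-1}\sum_{x}W(x)F(R-x^{k})\ll\lambda+\sum_{m}\frac{|a_{m}|}{(1+|m|)^{2}}.$$
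\end{lem}
\begin{proof}
Put $\psi(y)=\sum_{m}|a_{m}|(1+|m-y|)^{-2}$. Then $\sum_{y\in\Z}\psi(y)^{2}\ll1$, and $\psi(y)\asymp\psi(y')$ when $y-y'\ll1$. Write $u=1/(H\vartheta)\asymp1$. Classifying $m$ by the integer $l$ nearest to $m\vartheta$, we find from \eqref{window} that the sum in question is $\ll\psi(0)+S(u)$, where
$$S(u)=\sum_{1\leq|l|\leq CL/H}\psi(lHu)$$
and $C$ is a constant. As $R$ runs over a cell, $u$ runs over an interval of length $\asymp1/L$, on which $S$ varies by a bounded factor. It therefore suffices to show that the set of $u\asymp1$ with $S(u)\geq\lambda$ has measure $\lesssim\lambda^{-4}/H$.

At the cost of logarithms, we may restrict the sum to $D/2<l\leq D$, where $1\leq D\ll L/H$. Negative $l$ are treated in the same way. Put $\Delta=1/(HD)$, and note that $D^{3}\Delta\ll L^{2}/H^{3}\leq1$. Let $\mathcal{U}$ be a maximal $\Delta$-separated subset of the set on which the restricted sum is at least $\lambda$, and let $N=|\mathcal{U}|$. If $r(y)$ counts the pairs $(u,l)$ with $\lfloor lHu\rfloor=y$, then
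$$\lambda^{2}N^{2}\ll\Big(\sum_{y\in\Z}\psi(y)r(y)\Big)^{2}\ll\sum_{y\in\Z}r(y)^{2}\ll\cQ(D).$$
Lemma \ref{energy} gives $N\lesssim\lambda^{-4}D$. The measure of the set is at most $2N\Delta\lesssim\lambda^{-4}/H$, as required.
\end{proof}

\section{Integer points close to short arcs}\label{sec4}
Put $\delta=H/L^{2}=H^{3}/P^{2}$ and fix a large constant $C$. For $Y,Z\in[P/2,2P]$, let $N(Y,Z)$ be the maximum over real $r$ of the number of integer solutions of
\begin{equation}\label{arc}|y^{k}-z^{k}-r|\leq\delta P^{k-1},\qquad|y-Y|\leq CH,\qquad|z-Z|\leq CH.\end{equation}

\begin{lem}\label{points}
The mean value of $N(Y,Z)$ over $[P/2,2P]^{2}$ is $\lesssim H^{3/2}/L$.
\end{lem}
\begin{proof}
Put
$$\theta=(Y/Z)^{k-1},\qquad\eta=|\theta-1|,\qquad\kappa=\frac{(k-1)\theta}{2Y}\big(1-(Y/Z)^{k}\big).$$
The pairs with $\eta\ll1/L$ contribute $O(H/L)$ to the mean, since $N(Y,Z)\ll H$. We may thus suppose that $\eta L$ exceeds a large constant. If \eqref{arc} is soluble, we then have $|r|\asymp\eta P^{k}$.

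Suppose that $(y,z)$ and $(y+a,z+b)$ both satisfy \eqref{arc}. Taylor expansion gives
$$ay^{k-1}+\tfrac{k-1}{2}a^{2}y^{k-2}=bz^{k-1}+\tfrac{k-1}{2}b^{2}z^{k-2}+O(\delta P^{k-1}).$$
In particular $b=a(y/z)^{k-1}+O(H^{2}/P)$. We substitute this into the term containing $b^{2}$, and replace $(y,z)$ by $(Y,Z)$ in the coefficient of $a^{2}$. After division by $z^{k-1}$ both errors are $O(H^{3}/P^{2})$, and so
\begin{equation}\label{taylor}b=a(y/z)^{k-1}+\kappa a^{2}+O(\delta).\end{equation}
If $a\neq0$, this implies that $b/a=\theta+O(1/L)$. Put $\ell=LH^{-1/2}$, let $\mathcal{F}(\theta)$ be the set of pairs $(a,b)$ with this property and $1\leq a\leq\ell$, and write
$$\Sigma(\theta)=\sum_{(a,b)\in\mathcal{F}(\theta)}a^{-1}.$$
Here $a$ determines $b$, so $\Sigma(\theta)\ll\log P$.

Order the solutions of \eqref{arc} by their first coordinates, which are distinct. All but $O(H/\ell)$ of them have two neighbours $(y+a_{1},z+b_{1})$ and $(y-a_{2},z-b_{2})$ with $(a_{i},b_{i})\in\mathcal{F}(\theta)$. By \eqref{taylor}, these satisfy
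\begin{equation}\label{curv}\kappa=\frac{b_{1}/a_{1}-b_{2}/a_{2}}{a_{1}+a_{2}}+O\Big(\frac{\delta}{a_{1}a_{2}}\Big).\end{equation}
Also by \eqref{taylor}, the pair $(a_{1},b_{1})$ determines $z/y$ to within $O(\delta/a_{1})$. Since $(z/y)^{k}=1-r/y^{k}+O(\delta/P)$, it confines $y$ to an interval of length $O(P\delta/(\eta a_{1}))$. Separating the cases $a_{1}\leq P\delta/\eta$ and $a_{1}>P\delta/\eta$, we deduce that
$$N(Y,Z)\ll H/\ell+P\delta\eta^{-1}\Sigma(\theta)+E(Y,Z),$$
where $E(Y,Z)$ is the number of elements of $\mathcal{F}(\theta)^{2}$ satisfying \eqref{curv}.

We now use the coordinates $(Y,\theta)$, in which the uniform distribution on the square has density $O(1/P)$. For fixed $\theta$ the product $Y\kappa$ is constant, with modulus $\asymp\eta$. Hence \eqref{curv} restricts $Y$ to a set of measure $O(P^{2}\delta/(\eta a_{1}a_{2}))$, and
$$P^{-1}\int E\,dY\ll P\delta\eta^{-1}\Sigma(\theta)^{2}\lesssim P\delta\eta^{-1}\Sigma(\theta).$$
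On a dyadic range of $\eta$, the relevant pairs have $|b-a|\asymp\eta a$, so there are $O(\eta a)$ values of $b$ for each $a$. The integral of $\Sigma(\theta)$ over this range is therefore $O(\eta\ell/L)$. It follows that the mean value of $N(Y,Z)$ is
$$\lesssim H/L+H/\ell+P\delta\ell/L\ll H^{3/2}/L.\qedhere$$
\end{proof}

\begin{lem}\label{prune}
Let $\rho$ be spread at level $j<T$. There is a set $\cR\subset\Z$ such that $1_{\cR}\cG_{1}\rho$ is spread at level $j+1$ and $\cG_{1}\rho(\Z\setminus\cR)\lesssim P^{-\tau}$.
\end{lem}
\begin{proof}
The measure $\rho'=\cG_{1}\rho$ is supported on $[M',2M']$ and has mass $O(1)$. Partition the line into intervals of length $M''$. Let $\mathcal{H}$ be the union of those with $\rho'(I)>(\log n)/L'$, and suppose that there are $h$ of them. Convolving $1_{\mathcal{H}}$ with a multiple of the Fej\'er kernel of period $4M'$ and degree $\lfloor L'\rfloor$, we obtain a trigonometric polynomial $F$ with $1_{\mathcal{H}}\leq F\ll1$ whose coefficients are $O(h/L')$. Apply Lemma \ref{maximal} with $\lambda=H^{-1/5}$, and use \eqref{spread} on the exceptional cells. This gives
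$$\rho'(\mathcal{H})\ll h/L'+n^{\varepsilon}H^{-1/5}\leq\rho'(\mathcal{H})/\log n+n^{\varepsilon}H^{-1/5},$$
whence $\rho'(\mathcal{H})\lesssim H^{-1/5}\leq P^{-\tau}$.

Next, since $M'/L^{2}=\delta P^{k-1}$, the first bound in \eqref{spread} and Lemma \ref{points} yield
$$\sum_{|t-t'|\leq M'/L^{2}}\rho'(t)\rho'(t')\lesssim H^{-2}\cdot H^{3/2}/L=P^{-4/5+\tau/2}.$$
Partition the line into intervals $I$ of length $M'/L'^{2}$. Each is covered by $O(P^{2/k})$ intervals of length $M'/L^{2}$, so $\sum_{I}\rho'(I)^{2}\lesssim P^{-4/5+\tau}$. Those with $\rho'(I)>P^{-4/5+2\tau}$ therefore carry total mass $\lesssim P^{-\tau}$. We obtain $\cR$ by removing these intervals and $\mathcal{H}$. As $P_{j+1}\leq P$, both conditions \eqref{spread} hold at level $j+1$.
\end{proof}

\section{Analysis of one greedy step}\label{sec5}
\begin{prop}\label{transfer}
Let $\rho$ be spread at level $j<T$, and let $\cR$ be as in Lemma \ref{prune}. Suppose that $0<c\leq\tau/30$ and that
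\begin{equation}\label{bias}\|\rho\|_{j,\xi}\lesssim P^{-c}\qquad\text{whenever}\quad V/M'\leq|\xi|\leq L/M'.\end{equation}
Let $|\sigma|\lesssim\rho$ and $|f|\lesssim1$ pointwise, and put $\sigma'=1_{\cR}\cG_{f}\sigma$. Then, uniformly in $\alpha$,
$$\|\sigma'\|_{j+1,\alpha}\lesssim\sup_{|\xi-\alpha|\leq2/M''}\|\sigma\|_{j,\xi}+P^{-c/4}.$$
\end{prop}
\begin{proof}
On replacing $\sigma(R)$ by $\sigma(R)e(\alpha R)$ and $f(x)$ by $f(x)e(-\alpha x^{k})$, we may suppose that $\alpha=0$. Take $f$ to vanish outside $[P/2,2P]$. Write $\mathcal{N}=\|\sigma'\|_{j+1,0}$, and let $\mathcal{S}$ be the supremum in the statement. The function
$$\Phi(t)=M'\int_{|\xi|\leq1/M''}\overline{\widehat{\sigma'}(\xi)}e(\xi t)\,d\xi$$
satisfies $\sum_{t}\Phi(t)\sigma'(t)=\mathcal{N}^{2}$ and $\int|\Phi|^{2}=M'\mathcal{N}^{2}$. Since $1_{\cR}\cG_{1}\rho$ is spread at level $j+1$, we also have
$$\Phi(t)\ll M'\sum_{t'}\frac{|\sigma'(t')|}{M''+|t-t'|}\lesssim1,$$
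and in particular $\mathcal{N}\lesssim1$.

Expand $\omega_{1}(t/M')\Phi(t)$ on $[0,4M']$ as $\sum b_{m}e(\xi_{m}t)$, where $\xi_{m}=m/(4M')$. Then $\sum|b_{m}|^{2}\ll\mathcal{N}^{2}$. The terms with $|m|>5L'$ are negligible, and we discard them. Note that $5L'\leq L$. Let $\Xi$ be the set of $m$ with $|b_{m}|\geq1/V$, and let $B(t)$ be the sum of the remaining terms. Then
\begin{equation}\label{Bsize}|\Xi|\lesssim V^{2},\qquad\sum_{m\in\Xi}|b_{m}|\lesssim V,\qquad B(t)\lesssim V.\end{equation}
By Lemma \ref{prune}, we have $\mathcal{N}^{2}\lesssim|\Theta_{1}|+|\Theta_{2}|+P^{-\tau}$, where
$$\Theta_{1}=\sum_{m\in\Xi}b_{m}\sum_{t}e(\xi_{m}t)\cG_{f}\sigma(t),\qquad\Theta_{2}=\sum_{t}B(t)\cG_{f}\sigma(t).$$
The proposition will follow once we show that $\Theta_{1}\lesssim\mathcal{N}\mathcal{S}+n^{-1}$ and $\Theta_{2}\lesssim P^{-c/2}$.

\emph{The large coefficients.} The inner sum in $\Theta_{1}$ equals $\sum_{R}\sigma(R)e(\xi_{m}R)g_{m}(R)$, where
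$$g_{m}(R)=H^{-1}\sum_{x}f(x)\omega\Big(\frac{R-x^{k}}{M'}\Big)e(-\xi_{m}x^{k}).$$
As a function on $\mathbb{R}$, this is supported on $R\asymp M$, and its Fourier transform decays rapidly beyond $1/M'$. Fourier inversion and Cauchy's inequality therefore bound the inner sum by $\lesssim\mathcal{S}(M^{-1}\int|g_{m}|^{2})^{1/2}$, apart from a negligible error.

For fixed $R$ we use the inequality
$$\sum_{m}|\langle f,\varphi_{m}\rangle|^{2}\leq\langle f,f\rangle\max_{m}\sum_{m'}|\langle\varphi_{m},\varphi_{m'}\rangle|,$$
with $\varphi_{m}(x)=e(\xi_{m}x^{k})$ and the inner product weighted by $H^{-1}\omega((R-x^{k})/M')$. Together with \eqref{window}, it shows that
$$\sum_{m\in\Xi}|g_{m}(R)|^{2}\lesssim1+\sum_{\substack{m,m'\in\Xi\\|(m-m')\vartheta|>1/2}}\big(1+H\|(m-m')\vartheta\|\big)^{-2}.$$
Each term of the last sum has integral $O(M/H)$ over $R\asymp M$. Hence
$$M^{-1}\sum_{m\in\Xi}\int|g_{m}|^{2}\lesssim1+V^{4}/H\ll1,$$
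and Cauchy's inequality gives the desired bound for $\Theta_{1}$.

\emph{The small coefficients.} Write $d=R'-R$ and $F_{d}(t)=B(t)\overline{B(t+d)}$. Let $\pi(R,R')=L\rho(R)\rho(R')$ when $|d|\leq M'$, and $\pi(R,R')=0$ otherwise. By \eqref{spread}, the total mass of $\pi$ is $\lesssim1$. Cauchy's inequality in the variable $x$ removes $f$ and yields
\begin{equation}\label{CS}|\Theta_{2}|^{2}\lesssim\sum_{R,R'}\pi(R,R')\Big|H^{-1}\sum_{x}W_{R,R'}(x)F_{d}(R-x^{k})\Big|,\end{equation}
where $W_{R,R'}(x)=\omega((R-x^{k})/M')\,\omega((R'-x^{k})/M')$.

Divide the range of $d$ into $O(LV^{4})$ intervals of length $M'/(LV^{4})$, and choose a point $d_{0}$ in each. By \eqref{Bsize} and Bernstein's inequality, $F_{d}-F_{d_{0}}\lesssim V^{-2}$ uniformly when $d$ and $d_{0}$ lie in the same interval. The Fourier coefficients $a_{m}(d)$ of $F_{d}$ have $\ell^{2}$-norm $\lesssim V$. We apply Lemma \ref{maximal} to each $F_{d_{0}}$, suitably normalised, with $\lambda=V^{-2}$. Unless $R$ lies in one of $\lesssim V^{8}L/H$ cells depending on $d_{0}$, the modulus in \eqref{CS} is then
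$$\lesssim V^{-1}+\sum_{m}|a_{m}(d)|(1+|m|)^{-2}.$$
Since $M'/L=M/L^{2}$, the two bounds \eqref{spread} show that the pairs with $R$ in a given cell and $d$ in a given interval have $\pi$-mass $\lesssim P^{-4/5+2\tau}$. The modulus in \eqref{CS} is always $\lesssim V^{2}$. The exceptional pairs thus contribute
$$\lesssim V^{2}\cdot LV^{4}\cdot V^{8}LH^{-1}\cdot P^{-4/5+2\tau}=V^{14}P^{-\tau}=V^{-1}.$$
Consequently,
\begin{equation}\label{Theta2}|\Theta_{2}|^{2}\lesssim V^{-1}+\max_{m}\Big(\sum_{R,R'}\pi(R,R')|a_{m}(d)|^{2}\Big)^{1/2}.\end{equation}

Now $a_{m}(d)=\sum b_{l+m}\overline{b_{l}}e(-\xi_{l}d)$, the sum being over $l$ with $l,l+m\notin\Xi$. Hence $|a_{m}(d)|^{2}=\sum_{|h|\leq2L}w_{h}e(\xi_{h}d)$, where
$$\sum_{h}|w_{h}|\leq\Big(\sum|b_{l+m}b_{l}|\Big)^{2}\lesssim1,\qquad|w_{h}|\leq\sum|b_{l+m}b_{l}|^{2}\lesssim V^{-2}.$$
Majorising the condition $|d|\leq M'$ by a multiple of $\widehat{\Lambda}(d/M')$, we find that
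$$\sum_{R,R'}\pi(R,R')|a_{m}(d)|^{2}\ll\sum_{|h|\leq2L}|w_{h}|\,\|\rho\|_{j,\xi_{h}}^{2}\lesssim V^{-1}+P^{-2c}.$$
Here we used $\|\rho\|_{j,\xi_{h}}\lesssim1$ when $|h|\leq4V$, and \eqref{bias} otherwise. As $V^{-1}\leq P^{-2c}$, the bound \eqref{Theta2} gives $\Theta_{2}\lesssim P^{-c/2}$.
\end{proof}

\section{Iteration of the greedy step}\label{sec6}
The exponent in Proposition \ref{transfer} is divided by $4$ at each step. We restore it after every $J$ steps by subtracting one freely chosen power. Let $\nu_{j}$ be the uniform probability measure on the numbers $-z^{k}$ with $z\in\Z$ and $P_{j}/4<z\leq P_{j}/2$. Let $\mu_{j}$ be the corresponding measure with $z$ prime, so that $\mu_{j}\lesssim\nu_{j}$.

\begin{lem}\label{restart}
There is a number $c_{0}=c_{0}(\tau)\in(0,\tau/30]$ with the following property. If $\sigma$ is a probability measure on $[M,2M]$, then $\rho=\sigma*\nu_{j}$ is spread at level $j$, and
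$$\|\rho\|_{j,\xi}\ll P^{-c_{0}}\qquad\text{whenever}\quad V/M'\leq|\xi|\leq P^{J+3}/M.$$
\end{lem}
\begin{proof}
Intervals of lengths $M'$ and $M/L^{2}$ contain respectively $O(H)$ and $O(1)$ of the numbers $z^{k}$. This gives the first assertion. For the second, we have $|\widehat{\rho}|\leq|\widehat{\nu}_{j}|$, and so \eqref{fejer} shows that
$$\|\rho\|_{j,\xi}^{2}\ll\frac{1}{HP}\sum_{|a|\ll H}\Big|\sum_{z}\Lambda\big(\Psi_{a}(z)/M'\big)e\big(\xi\Psi_{a}(z)\big)\Big|,$$
where $\Psi_{a}(z)=(z+a)^{k}-z^{k}$ and $z$ runs over a subinterval of $(P/4,P/2]$. The terms with $|a|\leq HV^{-1/2}$ contribute $O(V^{-1/2})$. For the others, the number $A=|\xi a|P^{k-1}$ lies between $V^{1/2}$ and $P^{J+3}$, and the $i$-th derivative of $\xi\Psi_{a}$ has modulus $\asymp AP^{-i}$ for $1\leq i\leq J+6$. The weight is monotonic in $z$. By partial summation and the estimates of Kusmin--Landau and van der Corput \cite[Chapter 2]{GK}, the inner sum saves a power of $P$ depending only on $\tau$.
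\end{proof}

\begin{lem}\label{mass}
Let $\rho$ be spread at level $j$, and let $0\leq\sigma\lesssim\rho$ with $\sigma(\Z)\gg1$. Let $f$ be $\log P$ times the indicator function of the primes. Then $\cG_{f}\sigma(\Z)\gg1$.
\end{lem}
\begin{proof}
By Bazzanella and Perelli \cite[Theorem 2]{BP}, there are absolute constants $\theta_{0}<2/5$ and $\delta_{0}>0$ such that, for all $y\in[Y,2Y]$ outside a set of measure $O(Y^{1-\delta_{0}})$, the interval $(y,y+y^{\theta_{0}}]$ contains $\gg y^{\theta_{0}}/\log y$ primes. For each $R$, the real $x>0$ with $4M'/3\leq R-x^{k}\leq5M'/3$ form an interval of length $\asymp H$. If at most half of it is exceptional, then averaging over $y$ shows that it contains $\gg H/\log P$ primes. The other values of $R$ lie in $O(LP^{-\delta_{0}})$ cells, which have $\sigma$-mass $o(1)$ by \eqref{spread}.
\end{proof}

\begin{prop}\label{remainder}
Put $s_{1}=k+1+T+T/J$. There are a number $c_{1}=c_{1}(\tau)>0$ and a non-negative measure $\sigma$ on $[X^{k},2X^{k}]$ such that $\sigma(\Z)\gg1$ and
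$$\sup_{\alpha\in\grm}|\widehat{\sigma}(\alpha)|\lesssim X^{-c_{1}}.$$
Every point in the support of $\sigma$ has the form $n-p_{1}^{k}-\dots-p_{s_{1}}^{k}$, with primes $p_{i}>k+1$.
\end{prop}
\begin{proof}
Let $\sigma_{0}$ be the convolution of the unit mass at $n$ with $k+1$ copies of $\mu_{0}$. It is supported on $[M_{0},2M_{0}]$. Suppose that $i<T$ is a multiple of $J$, and that $\sigma_{i}\geq0$ has been constructed on $[M_{i},2M_{i}]$ with $1\ll\sigma_{i}(\Z)\lesssim1$. Put $\rho_{i}=\sigma_{i}(\Z)^{-1}\sigma_{i}*\nu_{i}$, and then replace $\sigma_{i}$ by $\sigma_{i}*\mu_{i}$. This does not increase $|\widehat{\sigma}_{i}|$, and now $\sigma_{i}\lesssim\rho_{i}$. For $i\leq j<i+J$, let $\cR$ be the set attached to $\rho_{j}$ by Lemma \ref{prune}, take $f$ as in Lemma \ref{mass}, and define
$$\rho_{j+1}=1_{\cR}\cG_{1}\rho_{j},\qquad\sigma_{j+1}=1_{\cR}\cG_{f}\sigma_{j}.$$
By Lemmata \ref{prune}, \ref{restart} and \ref{mass}, each $\rho_{j}$ is spread at level $j$, and we have $0\leq\sigma_{j}\lesssim\rho_{j}$ and $\sigma_{j}(\Z)\gg1$. We then discard $\rho_{i+J}$ and start the next block from $\sigma_{i+J}$. The measure $\sigma=\sigma_{T}$ has the required mass and support.

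We claim that within a block one has
\begin{equation}\label{block}\|\rho_{j}\|_{j,\xi}\lesssim P_{j}^{-4^{i-j}c_{0}}\qquad\text{whenever}\quad V_{j}/M_{j+1}\leq|\xi|\leq2^{i-j}P_{i}^{J+3}/M_{i}.\end{equation}
For $j=i$ this is Lemma \ref{restart}. When $j<i+J$ we have
$$V_{j}/M_{j+1}\leq1/M_{j+2}\leq L_{j}/M_{j+1}\leq P_{i}^{J+1}/M_{i}.$$
Hence the range in \eqref{block} contains that in \eqref{bias}. It also contains every point within $2/M_{j+2}$ of the range for $j+1$. The claim follows by induction from Proposition \ref{transfer}, applied with $\sigma=\rho=\rho_{j}$ and $f=1$.

We may therefore apply Proposition \ref{transfer} to every $\sigma_{j}$ with $c=4^{-J}c_{0}$. Put $c_{1}=c/4$. The number of steps does not depend on $n$, and $P_{j}\geq X$. It follows that
\begin{equation}\label{chain}\|\sigma\|_{T,\alpha}\lesssim\sup_{|\xi-\alpha|\leq3/M_{T+1}}\|\sigma_{0}\|_{0,\xi}+X^{-c_{1}}.\end{equation}

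Let $\alpha\in\grm$ and $|\xi-\alpha|\leq4/M_{T+1}=4X^{\beta-k}$. Then $q+X^{k}|q\xi-a|\geq X^{1/10}$ for all coprime $a$ and $q\geq1$, since otherwise $\alpha$ would lie in $\grM$. By \cite[Lemma 2.2]{KW}, the sum $\sum_{Y<p\leq2Y}e(\xi p^{k})$ is either $O(Y^{1-1/(3k(k-1))+\varepsilon})$, or else is $O\big(Y^{1+\varepsilon}(q+Y^{k}|q\xi-a|)^{-1/2}\big)$ for some coprime $a$ and $q$. Taking $Y=P_{0}/4$ and recalling \eqref{TX}, we obtain
$$|\widehat{\mu}_{0}(\xi)|^{k}\lesssim P_{0}^{-1/(3k)}+X^{-k/20}\ll X^{-1/3}.$$
The remaining copy of $\mu_{0}$ satisfies $\|\mu_{0}\|_{0,\xi}\lesssim1$, by \eqref{fejer}. Thus \eqref{chain} gives $\|\sigma\|_{T,\alpha}\lesssim X^{-c_{1}}$. Finally, we have $\sigma(t)=\omega_{1}(t/M_{T})\sigma(t)$. Fourier inversion for $\omega_{1}$ and Cauchy's inequality then show that $\widehat{\sigma}(\alpha)\ll\|\sigma\|_{T,\alpha}$, apart from a negligible error.
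\end{proof}

\section{The major arcs and Proof of Theorem \ref{main}}\label{sec7}
Let $u\geq4k$ be a fixed integer and put $Y=(4u)^{-1/k}X$. Let $g(\alpha)$ be the mean of $e(\alpha p^{k})$ over the primes $Y<p\leq2Y$.

\begin{lem}\label{major}
If $X^{k}/2\leq m\leq2X^{k}$ and $m\equiv u\pmod{K(k)}$, then
$$\int_{\grM}g(\alpha)^{u}e(-\alpha m)\,d\alpha\gg X^{-k}.$$
\end{lem}
\begin{proof}
Kumchev \cite[Theorem 2]{Kum} shows that if $(a,q)=1$, $q\leq Q\leq Y$ and $|q\alpha-a|<QY^{-k}$, then
$$g(\alpha)\ll Q^{1/2}Y^{-9/20+\varepsilon}+\frac{q^{\varepsilon}(\log Y)^{C}}{(q+Y^{k}|q\alpha-a|)^{1/2}}$$
for some constant $C$. We apply this on $\grM$ with $Q=2X^{4/5}$. The first term is $O(X^{-1/20+\varepsilon})$, and $\grM$ has measure $O(X^{8/5-k})$. Let $\grN$ be the union of the arcs $|\alpha-a/q|\leq(\log X)^{A}X^{-k}$ with $q\leq(\log X)^{A}$. When $A$ is large enough, it follows that the integral of $|g|^{u}$ over $\grM\setminus\grN$ is $o(X^{-k})$.

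On $\grN$ we have the classical evaluation by the Siegel--Walfisz theorem \cite[Chapters VII and VIII]{Hua}. It gives $(\mathfrak{S}(m)\mathfrak{J}(m/Y^{k})+o(1))Y^{-k}$, where $\mathfrak{S}(m)$ is the singular series for sums of $u$ prime $k$-th powers, and $\mathfrak{J}$ is the density of $y_{1}^{k}+\dots+y_{u}^{k}$ for independent $y_{i}$ uniform on $[1,2]$. One has $\mathfrak{S}(m)\gg1$ when $u\geq3k+1$ and $m\equiv u\pmod{K(k)}$, by \cite[Theorem 12]{Hua}. Also $m/Y^{k}$ lies in the compact subset $[2u,8u]$ of $(u,2^{k}u)$, so $\mathfrak{J}(m/Y^{k})\gg1$.
\end{proof}

\emph{Proof of Theorem \ref{main}}. Take $\sigma$, $s_{1}$ and $c_{1}$ from Proposition \ref{remainder}, and put $t=\lceil k\log(2k/c_{1})\rceil$. By \eqref{TX},
$$s_{1}+2t+4k\leq\Big(2+\frac{1+\tau}{3/5-\tau}\Big)k\log k+C(\tau)k,$$
where $C(\tau)$ depends only on $\tau$. Choose $\tau$ small in terms of the number $\varepsilon$ in the theorem. For large $k$, the hypothesis on $s$ then ensures that $u=s-s_{1}-2t\geq4k$.

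For $1\leq i\leq t$ put $Y_{i}=(X/8)^{(1-1/k)^{i-1}}$. Let $U$ be the distribution of $p_{1}^{k}+\dots+p_{t}^{k}$, where the primes $p_{i}\in(Y_{i},2Y_{i}]$ are chosen uniformly and independently. Since $Y_{i+1}^{k}=Y_{i}^{k-1}$, the value of the sum leaves $O(1)$ choices for $p_{1}$, then $O(1)$ choices for $p_{2}$, and so on. Hence
$$\int_{0}^{1}|\widehat{U}(\alpha)|^{2}d\alpha\lesssim(Y_{1}\cdots Y_{t})^{-1}\ll X^{-k+k(1-1/k)^{t}}\leq X^{-k+c_{1}/2}.$$
By orthogonality, the integral
$$\int_{0}^{1}g(\alpha)^{u}\,\widehat{U}(\alpha)^{2}\,\widehat{\sigma}(-\alpha)\,d\alpha$$
counts certain prime solutions of \eqref{WG} with non-negative weights. Proposition \ref{remainder} shows that the contribution of $\grm$ is $\lesssim X^{-k-c_{1}/2}$. The contribution of $\grM$ is
$$\sum_{R,v_{1},v_{2}}\sigma(R)U(v_{1})U(v_{2})\int_{\grM}g(\alpha)^{u}e\big(-\alpha(R-v_{1}-v_{2})\big)\,d\alpha.$$
In every non-zero term, the integer $m=R-v_{1}-v_{2}$ lies in $[X^{k}/2,2X^{k}]$. Every prime $p>k+1$ satisfies $p^{k}\equiv1\pmod{K(k)}$, and so $m\equiv n-s_{1}-2t\equiv u\pmod{K(k)}$. By Lemma \ref{major}, the last sum is $\gg\sigma(\Z)X^{-k}\gg X^{-k}$. The integral is therefore positive for large $n$, and the theorem follows. \qed

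\end{document}
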